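\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\title{Zariski density of a single non-ordinary family of Hilbert modular forms.}
\author{Claude}
\date{Autonomous unpublished manuscript}

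\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a totally real field and let $p$ be any prime. For Hilbert modular forms with trivial central character on a definite quaternion algebra, the eigenvariety has dimension $[F:\Q]$ and the spectrum of the big Hecke algebra has dimension $2[F:\Q]$. Assume that the residual representation is absolutely irreducible. We prove that each component of the eigenvariety which is non-ordinary at all places above $p$ is, by itself, Zariski dense in a component of this spectrum. The prime $p$ may be inert or arbitrarily ramified. When there is only one place above $p$, a subfamily of dimension one is already dense.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction.}

\subsection{Background.}
In \cite{Na09}, Nakamura classified the two dimensional split trianguline representations of $G_K$ for every finite extension $K$ of $\Q_p$, and he asked two questions for $K\neq\Q_p$. The first was whether overconvergent Hilbert eigenforms of finite slope give trianguline representations. Kedlaya--Pottharst--Xiao and Liu showed that they do (\cite{KPX}, \cite{Li}). The second was whether trianguline points are Zariski dense in deformation spaces. This is also true, by work of Nakamura and of B\"ockle--Iyengar--Pa\v{s}k\=unas (\cite{Na13}, \cite{BIP}). Global density theorems were proved by Gouv\^ea--Mazur and B\"ockle over $\Q$ (\cite{GM}, \cite{Bo}), and by Chenevier, Allen and Hernandez--Schraen, among others, in greater generality (\cite{Ch11}, \cite{Al19}, \cite{HS}).

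These density theorems come from the infinite fern. A crystalline point lies on one trianguline family for each of its refinements, each family contains further crystalline points, and one takes the union of all the families reached in this way. The argument has to change the refinement, and for Hilbert eigenvarieties it is not known whether this can be done without leaving an irreducible component. So it does not determine the closure of a given family.

An ordinary family is closed, and it has half the dimension of the deformation space. In this article we show that a family of positive slope behaves in the opposite way: no power series equation holds on it unless it holds on a whole component of the Hecke algebra. The main difficulty is at the places with $K\ne\Q_p$.

\subsection{Contents of this article.}
Let $F$ be a totally real field and let $P$ be a non-empty set of places above $p$. Put $d_v:=[F_v:\Q_p]$ and $d_P:=\sum_{v\in P}d_v$. In section 1 we recall the big Hecke algebra $\T$ and the eigenvariety $\cE$ of a totally definite quaternion algebra over $F$, with the weights varying at $P$. The tame level is arbitrary, the central character is trivial, and we localize at an absolutely irreducible residual representation. The dimension of $\cE$ is $d_P$. The most important case is the one where $P$ contains all places above $p$, so that $d_P=[F:\Q]$. Our main theorem is the following.

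\begin{thm}[Theorem \ref{main}]\label{A}
Let $Z$ be an irreducible component of $\cE$ which is non-ordinary at every $v\in P$. Then the Zariski closure of the image of $Z$ in $\Spec\T[1/p]$ is an irreducible component of $\Spec\T[1/p]$. Its dimension is $2d_P$.
\end{thm}

A function which vanishes on a non-empty open subset of $Z$ vanishes on $Z$. So Cohen's structure theorem gives the following consequence, which applies to arbitrarily small Coleman families.

\begin{corollary}
Let $Z'$ be a non-empty open subset of such a $Z$. The image of $\T$ in $\cO(Z')$ has Krull dimension $1+2d_P$. In particular there are $2d_P$ elements of the maximal ideal of $\T$ whose restrictions to the $d_P$-dimensional space $Z'$ satisfy no non-zero power series relation with integral coefficients.
\end{corollary}

When $P$ has one element, it is enough to move one of the weights.

\begin{thm}[Theorem \ref{curve}]\label{B}
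Let $P=\{v\}$, let $Z$ be a non-ordinary component, and fix an embedding $\sigma$ of $F_v$. For every sufficiently large even $k$, consider the curve in $Z$ on which the weight is $k$ at all embeddings other than $\sigma$. Its Zariski closure is an irreducible component of $\Spec\T[1/p]$, of dimension $2d_v$.
\end{thm}

\begin{rem}
Closures are taken in the scheme $\Spec\T[1/p]$. We make no claim about the rigid analytic Zariski topology. For $d_v>1$ the curve of Theorem \ref{B} is not dense in that topology, because some of its Sen weights are constant.
\end{rem}

For $P=\{v\}$ the proof has four steps.
\begin{itemize}
\item[Step 1]: In a trianguline family, the slope cannot tend to infinity at an interior point, and it cannot remain of constant positive size at the boundary of weight space.
\item[Step 2]: Near the boundary, $Z$ has an unbounded number of points of bounded slope.
\item[Step 3]: A Hecke operator which vanishes on $Z$ is a zero divisor on completed homology.
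\item[Step 4]: Completed homology has no embedded primes over $\T$.
\end{itemize}
They occupy sections 2, 3, 4 and 5. The case of general $P$ is deduced at the end of section 5.

We explain step 3. A Hecke operator $f$ which is injective on completed homology imposes a differential equation on the overconvergent forms that it kills. These forms are functions of $d_v$ variables, so for $d_v>1$ the equation may have infinitely many independent solutions. However, forms of bounded slope are locally polynomial in every variable whose weight is a large integer. Fixing all the weights but one, we obtain an equation in one variable. The remaining weight moves on a connected Lubin--Tate curve, which reaches all characters of finite order. We use this curve to carry the points of step 2 from the boundary to a fixed small disc, where the equation has only finitely many independent solutions.

\begin{rem}
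Steps 1 and 2 are related to the properness of the eigencurve (\cite{DL}; see \cite{Zh} for recent work on Hilbert eigenvarieties), to its components of finite degree (\cite{HN}), and to the halo theorems for split $p$ (\cite{LWX}, \cite{JN}, \cite{RZ}). The idea that such statements force infinite degree is due to Chenevier, see \cite{HN}. We prove what we need directly for every $K$. Lemma \ref{gap} refines the estimates of Cherbonnier--Colmez \cite{CC}, and Proposition \ref{interior} uses an idea from the theory of $p$-adic exponents of Christol and Mebkhout. The action of Iwasawa algebras by differential operators is taken from Ardakov--Wadsley \cite{AW}, and Fu \cite{Fu} used their methods to bound multiplicities. Forms which are analytic at only some embeddings were studied by Ding \cite{Di}. Step 4 combines the fern with a density argument of Emerton--Pa\v{s}k\=unas \cite{EP} and the vanishing theorem of Newton--Thorne \cite{NT}.
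\end{rem}

\subsection*{Notation.}
$E$ is a sufficiently large finite extension of $\Q_p$ with integer ring $\cO$, and $\val(p)=1$. For a reduced affinoid algebra $S$, $\val$ is the spectral valuation and $S^\circ$ is the unit ball. For a finite extension $K$ of $\Q_p$ we fix a uniformizer $\pi$, with Lubin--Tate character $\chi_{\mathrm{LT}}$. The cyclotomic character $\chi$ has Sen weight $1$, and $\Gamma_K:=\mathrm{Gal}(K(\zeta_{p^\infty})/K)$. A character $\kappa$ of $\cO_K^\times$ equals $\prod_\tau\tau^{\wt_\tau\kappa}$ near $1$, where $\tau$ runs over the embeddings $K\hookrightarrow E$. We extend $\kappa$ to $K^\times$ by $\kappa(\pi)=1$.

$D(V)$ is the $(\varphi,\Gamma_K)$-module of $V$ over the Robba ring. $\cR(\delta)$ is the rank one module attached to a character $\delta$ of $K^\times$, normalized as in \cite{Na09}. If $\Hom(\cR(\delta),\cR(\delta'))\ne0$, then $\delta/\delta'=\prod_\tau\tau^{m_\tau}$ with integers $m_\tau\ge0$ (\cite[Proposition 2.14]{Na09}). The unramified character sending $\pi$ to $a$ is $\mathrm{unr}(a)$. A \emph{period of $V$ with eigenvalue $a$} is a non-zero morphism $\cR(\mathrm{unr}(a))\to D(V)$.

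\section{Hecke algebras and eigenvarieties.}
In this section we fix our objects and recall the known results that we use.

\subsection{Completed homology.}
Let $B$ be a totally definite quaternion algebra over $F$, split above $p$, and let $\mathbf{G}$ be the adjoint group of $B^\times$. Fix a tame level $U^p$. For $w\mid p$, let $I_w\subset\mathrm{PGL}_2(\cO_{F_w})$ be the upper Iwahori subgroup. For every embedding $\tau:F\hookrightarrow E$ which does not induce a place of $P$, fix an integer $n_\tau\ge0$. Consider the Banach space of continuous functions
\[
\mathbf{G}(F)\backslash\mathbf{G}(\mathbb{A}_{F,f})/U^p\longrightarrow\bigotimes_\tau\bigl(\mathrm{Sym}^{2n_\tau}\otimes{\det}^{-n_\tau}\bigr)\circ\tau
\]
which are equivariant under $\prod_{w\mid p,\,w\notin P}I_w$. The completed $\cO$-algebra generated by the unramified Hecke operators $T_{\mathfrak l}$ on this space is a finite product of complete noetherian local rings.

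We fix a factor $\T$ whose residual Galois representation is absolutely irreducible. Let $\Pi$ be the corresponding direct summand of the Banach space, and let $M$ be the dual of $\Pi$. There is a representation $\rho:G_F\to\mathrm{GL}_2(\T)$ with determinant $\chi^{-1}$, for which the geometric Frobenius at $\mathfrak l$ has trace $T_{\mathfrak l}$. It makes $\T$ a reduced and $\cO$-flat quotient of a universal deformation ring $R$.

The group $G:=\prod_{v\in P}\mathrm{PGL}_2(F_v)$ acts on the right on $M$. For a small uniform open subgroup $H$, the ring $\Lambda(H):=E\otimes_{\cO}\cO[[H]]$ is a noetherian domain, and $M$ is finite free over it. After extending scalars to $\bar E$, the locally algebraic vectors of $\Pi$ are a direct sum of irreducible representations attached to classical eigenforms (\cite{Em}).

\subsection{The eigenvariety.}
Put $\cO_P:=\prod_{v\in P}\cO_{F_v}$, and let $\cW$ be the space of characters of $\cO_P^\times$. Let $\kappa$ be a point, or an affinoid family of points, of $\cW$, and let $m$ be large. Let $\cA_\kappa$ be the space of functions on $\cO_P$ which are given on each coset $b+p^m\cO_P$ by a convergent power series in the variables $\tau((z-b)/p^m)$. The integral matrices $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ at $v$ with $\pi_v\mid c$, $\pi_v\nmid d$ and $\det g\neq0$ act by
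\[
(\phi|g)(z):=\kappa\Bigl(\frac{(cz+d)^2}{\det g}\Bigr)\phi\Bigl(\frac{az+b}{cz+d}\Bigr).
\]
The space $\cS(\kappa)$ of overconvergent forms consists of the continuous $\prod_{v\in P}I_v$-equivariant maps $\Phi:M\to\cA_\kappa$. Put $(U_v\Phi)(x):=\sum_i\Phi(xg_i^{-1})|g_i$, where $g_i=\left(\begin{smallmatrix}\pi_v&0\\ \pi_vi&1\end{smallmatrix}\right)$ and $i$ runs modulo $\pi_v$. This operator has norm at most one. We write $\partial_\tau$ for the derivative with respect to $\tau(z)$.

\begin{lemma}\label{theta}
Let $\tau$ lie above $v\in P$, and assume that $\wt_\tau\kappa=n\in\Z_{\ge0}$. If $U_v\Phi=a\Phi$ and $\val a<(2n+1)\val\pi_v$, then $\partial_\tau^{2n+1}\Phi=0$.
\end{lemma}
\begin{proof}
By Bol's identity, $\theta:=\partial_\tau^{2n+1}$ maps $\cS(\kappa)$ to $\cS(\kappa\tau^{-2n-1})$, and $\theta U_v=\tau(\pi_v)^{2n+1}U_v\theta$. A non-zero $\theta\Phi$ would therefore have a $U_v$-eigenvalue of negative valuation.
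\end{proof}

The eigenvariety $\cE$ is the reduced closed subspace of $(\mathrm{Spf}\,\T)^{\mathrm{rig}}\times\cW\times\mathbb{G}_m^P$ whose points of weight $\kappa$ are the systems of eigenvalues of $\T$ and the $U_v$ on $\cS(\kappa)$, the eigenvalues $a_v$ of $U_v$ being non-zero. We call a point \emph{very classical} if its weight is $\prod_\tau\tau^{n_\tau}$ with $n_\tau\in\Z$, and $\val a_v<n_\tau\val\pi_v$ for all $v\in P$ and all $\tau$ above $v$. By Lemma \ref{theta}, such a point comes from a classical form of weights $2n_\tau+2$.

\begin{thm}\label{known}
\begin{itemize}
\item[$(1)$] $\cE$ is equidimensional of dimension $d_P$, and it is finite over the Fredholm hypersurface of $\prod_{v\in P}U_v$. Locally it is the support of a Hecke stable, finite projective direct summand of $\cS(\kappa_\Omega)$, where $\kappa_\Omega$ is the universal character of an open affinoid $\Omega\subset\cW$. The fibres of this summand are the corresponding generalized eigenspaces. The locus $\val a_v=0$ is open and closed.
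\item[$(2)$] The very classical points are Zariski dense in every irreducible component.
\item[$(3)$] Let $y\in\cE$ have weight $\kappa=(\kappa_v)_v$ and let $v\in P$. The Sen weights of $\rho_y|_{G_{F_v}}$ at $\tau$ are $\wt_\tau\kappa$ and $-1-\wt_\tau\kappa$. The representation $\rho_y|_{G_{F_v}}\otimes\kappa_v(\chi_{\mathrm{LT}})^{-1}$ has a period with eigenvalue $a_v(y)$.
\end{itemize}
\end{thm}
\begin{proof}
For (1) and (2), see \cite{Bu} and \cite[\S6]{Ch04}; the locus $\val a_v=0$ is cut out by Hida's idempotent. The assertions of (3) hold at very classical points by local-global compatibility. They extend to all points by the analyticity of the Sen polynomial and by \cite[Theorem 6.3.9]{KPX}.
\end{proof}

A component is \emph{non-ordinary at $v$} if $\val a_v>0$ on it.

\begin{rem}\label{CM}
A very classical point with $\val a_v>0$ is not CM. Indeed, for a CM form unramified at $v$, the slope $\val a_v$ is either a partial sum of the numbers $(2n_\tau+1)\val\pi_v$ or half of their total.
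\end{rem}

\section{Slopes in families of trianguline representations.}
In this section $K$ is any finite extension of $\Q_p$. We prove the two local results of step 1.

\subsection{Gaps in the spectrum of $\Gamma_K$.}
Let $\mathbf{A}_K^\dagger$ be the ring of overconvergent elements of Fontaine's ring $\mathbf{A}_K$. Its residue field is a finite separable extension of $\mathbb{F}_p((\varepsilon-1))$, with the valuation $\ord(\varepsilon-1)=1$. Let $u\in\mathbf{A}_K^\dagger$ lift a uniformizer $\bar u$, and let $K_0'$ be the maximal absolutely unramified subfield of $K(\zeta_{p^\infty})$. For a reduced affinoid algebra $S$ put
\[
v_r\Bigl(\sum_ia_iu^i\Bigr):=\inf_i(\val a_i+ir\ord\bar u),\qquad a_i\in K_0'\otimes_{\Q_p}S.
\]
For a closed interval $J$, let $\cR_S^J$ be the ring of Laurent series which converge for all $v_r$, $r\in J$.

We use the following standard facts, valid for small $r$. If $g\in\mathbf{A}_K^\dagger$ has reduction $\bar g\ne0$, then $g$ is a unit of $\cR_S^J$ and $v_r(g)=r\ord\bar g$. The group $\Gamma_K$ preserves $v_r$, and $v_r(\varphi g)=v_{pr}(g)$. Finally
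\begin{equation}\label{dec}
\cR_S^J=\bigoplus_{a=0}^{p-1}[\varepsilon]^a\varphi(\cR_S^{pJ}),
\end{equation}
and the projections lower $v_r$ by at most $O(r)$. For the last point, note that $1,u,\dots,u^{p-1}$ is an orthogonal basis over the image of $\varphi$, and that the change of basis lies in $\mathrm{GL}_p(\varphi(\mathbf{A}_K^\dagger))$.

Write $\varepsilon-1=g(\bar u)$, so that $g'\neq0$. If $\gamma\in\Gamma_K$ is close to $1$ and $\val(\chi(\gamma)-1)=\ell$, Taylor's formula gives $\ord(\gamma\bar u-\bar u)=p^\ell-\ord g'(\bar u)$. We fix such a $\gamma$, acting trivially on $K_0'$, with $\ell\ge2$ so large that $\ord(\gamma\bar u/\bar u-1)\ge\frac34p^\ell$. Then, for small $r$,
\begin{equation}\label{small}
v_r((\gamma-1)g)\ge v_r(g)+\tfrac34p^\ell r\qquad(g\in\cR_S^J).
\end{equation}
We say that a pair $(s,r)$ of positive numbers is \emph{good of depth $N$}, for $N\in\Z_{\ge0}$, if
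\[
\tfrac12p^{\ell+N}r<s<\tfrac34p^{\ell+N}r\quad\text{and}\quad s\le s_0.
\]
Here $s_0<1$ is fixed so small that the facts above hold at all radii up to $p^Nr$. For a good pair, $s/r$ is not a power of $p$.

\begin{lemma}\label{gap}
Let $\lambda\in S^\times$. Assume that $(\val\lambda(y),r)$ is good of depth $N$ for all points $y$ of $S$ and all $r\in J$. Then $\gamma-1-\lambda$ is bijective on $\cR_S^J$. If $S$ is a field, then
\[
v_r((\gamma-1-\lambda)g)\le v_r(g)+c\val\lambda,
\]
where $c$ depends only on $K$ and $\gamma$.
\end{lemma}
\begin{proof}
Iterating \eqref{dec}, we write $\cR_S^J$ as the direct sum of $\varphi^N(\cR_S^{p^NJ})$ and the modules $\varphi^i([\varepsilon]^a\varphi(\cR_S^{p^{i+1}J}))$ with $0\le i<N$ and $a\ne0$. The summands are stable under $\gamma$. The projections lower $v_r$ by $O(r+pr+\dots+p^{N-1}r)$, which is $O(\val\lambda)$ uniformly in $N$.

On the first summand, $\gamma-1$ raises $v_r$ by at least $\frac34p^{\ell+N}r$, so $\lambda$ dominates $\gamma-1$. On the summand $(i,a)$, the operator $\gamma-1$ corresponds to $\vartheta\gamma+(\gamma-1)$ on $\cR_S^{p^{i+1}J}$, where $\vartheta:=[\varepsilon]^{a(\chi(\gamma)-1)/p}-1$. The element $\vartheta$ is a unit, and $v_{p^{i+1}r}(\vartheta)=p^{\ell+i}r$. By \eqref{small}, $\gamma-1$ is bijective on this summand and raises $v_r$ by exactly $p^{\ell+i}r\le\frac12p^{\ell+N}r$. So here $\gamma-1$ dominates $\lambda$. In both cases a geometric series inverts $\gamma-1-\lambda$, and over a field the inverse lowers $v_r$ by at most $\val\lambda$.
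\end{proof}

We assume $K_0'\subset E$. Then $\cR_S^J$ is a product of rings of Laurent series over $S$, and from now on we work in one fixed factor. Put $Q:=p^{[K_0':\Q_p]}$ and $\varphi_1:=\varphi^{[K_0':\Q_p]}$. A period with eigenvalue $a$ gives a non-zero element $x$ of this factor of $D(V)$ such that
\[
\gamma x=x,\qquad\varphi_1x=a^{[K_0':K_0]}x,
\]
where $K_0:=K\cap K_0'$. The second equation shows that $x$ is defined at all radii at which $D(V)$ is defined.

\subsection{The valuation attached to a lattice.}
Let $V^\circ$ be a stable lattice in a representation $V$ over a finite extension of $E$. For a finite extension $L/K$, an \emph{integral basis} is a basis of the overconvergent \'etale module of $V^\circ|_{G_L}$ over $\mathbf{A}_L^\dagger$. Such bases exist for all $L$, including $L=K$, by \cite{CC}. Let $v_r(x)$ be the minimum of the valuations of the coordinates of $x$ in an integral basis, computed in any factor above the fixed one.

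An element $g$ with integral coefficients satisfies $v_r(g)\ge-O(r)$ as $r\to0$. This applies to the matrices of $\varphi_1$ and $\gamma$, to changes of integral basis, and to their inverses. Hence
\[
\nu_r(x):=\lim_{k\to\infty}v_{r/Q^k}(\varphi_1^kx)
\]
exists and does not depend on $L$ or on the basis. It satisfies $\nu_{r/Q}(\varphi_1x)=\nu_r(x)$.

If $V^\circ$ is a free representation over $S^\circ$, then for a suitable $L$ there is an integral basis over the whole of $S$ (\cite[Proposition 4.2.8]{BC}). In this basis the limit is uniform on $S$.

\begin{lemma}\label{pair}
Assume that $\dim V=2$ and that $\det V$ factors through $\Gamma_K$. Let $e$ be a basis of $\det V^\circ$, with $\gamma e=(1+\lambda)e$. Let $J$ be an interval of positive length such that $(\val\lambda,r)$ is good for all $r\in J$. Suppose that $x,x'\in D(V)^J$ satisfy
\[
\gamma x=x,\qquad\gamma x'=(1+\lambda)x',\qquad x\wedge x'=e.
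\]
Then $-c\val\lambda\le\nu_r(x)+\nu_r(x')\le0$ for $r\in J$.
\end{lemma}
\begin{proof}
By continuity we may take $r$ irrational, so that $\cR^{[r,r]}$ is a field. The hypotheses are preserved by $\varphi_1^k$. So we may compute with $v_r$ in an integral basis over $K$, with errors $o(1)$ as $k\to\infty$. The upper bound follows from $v_r(x\wedge x')=o(1)$.

Order the basis so that $v_r(x_1)=v_r(x)$, and put $g:=x_1'/x_1$. The first coordinate of $x'-gx$ is zero, and $v_r(x'-gx)=-v_r(x)+o(1)$. Moreover
\[
(\gamma-1-\lambda)(x'-gx)=-\bigl((\gamma-1-\lambda)g\bigr)x.
\]
Lemma \ref{gap} gives $v_r(gx)+c\val\lambda\ge-v_r(x)-o(1)$. The lower bound follows from $x'=gx+(x'-gx)$.
\end{proof}

\subsection{Slopes near the boundary.}

\begin{prop}\label{boundary}
Let $C$ be a smooth rigid curve over $E$, let $V$ be given by a continuous homomorphism $G_K\to\mathrm{GL}_2(\cO(C)^\circ)$, and let $a\in\cO(C)^\times$. Assume the following.
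\begin{itemize}
\item[$(1)$] $\det V$ factors through $\Gamma_K$, and $\lambda:=(\det V)(\gamma)-1$ is a finite flat surjection from $C$ to an annulus $0<\val\lambda\le s_1$.
\item[$(2)$] Every $V_y$ has a period with eigenvalue $a(y)$, and has $0$ as a Sen weight at every embedding.
\end{itemize}
Then the function $w\mapsto\sum_{\lambda(y)=w}\val a(y)$ does not lie between two positive constants. Here the sum is over geometric points, counted with multiplicity.
\end{prop}
\begin{proof}
Suppose that it does. Let $m$ be the degree of $C$ over the annulus. Fix an integer $j\ge1$ and a small rational number $s_2>0$. Let $S_0$ be the ring of the annulus $2^{-j}s_2\le\val\lambda\le s_2$, and let $S$ be the ring of its preimage in $C$. Choose $N$ large, and choose rational numbers $\alpha$ and $\beta=\frac54\alpha$ such that $(s,\alpha s)$ and $(s,\beta s)$ are good of depth $N$.

First we construct two sections $x$ and $x'$. The $S$-module $\Hom(\cR(\mathrm{unr}(a)),D(V_S))$ is finite and torsion free. By (2) and the finiteness and base change theorem \cite[Theorem 4.4.5]{KPX}, it has positive rank everywhere. Let $\cL$ be a direct summand of rank one, and let $x\in D(V_S)\otimes_S\cL^{-1}$ be the tautological period. Every $x_y$ is non-zero, because a period which vanishes at $y$ can be divided locally by a uniformizer at $y$.

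We claim that $x_y$ has no zero of radius $r$ when $(\val\lambda(y),r)$ is good. If $x_y$ has a zero, the saturation of its image has parameter $\mathrm{unr}(a(y))\prod_\tau\tau^{-m_\tau}$ with some $m_\tau>0$, and the zero is a zero of $t=\log[\varepsilon]$. So $r\in\frac1{p-1}p^{\Z}$. The Sen weights of $V_y$ at $\tau$ are $0$ and $-m_\tau$. Hence $1+\lambda(y)=\zeta\chi(\gamma)^{-m_\tau}$ for a root of unity $\zeta$, and $\val\lambda(y)=\val(\zeta-1)\in\frac1{p-1}p^{\Z}$. So the pair is not good.

Now restrict to a closed rectangle of good pairs $(s,r)$ of depth $N$. By the claim there is a section $x''$ of $D(V_S)\otimes_S\cL$ with $x\wedge x''=e$, where $e$ is the standard basis of $\det V$. Then $(\gamma-1-\lambda)x''=bx$ for a function $b$ with values in $\cL^{\otimes2}$. By Lemma \ref{gap},
\[
x':=x''-\bigl((\gamma-1-\lambda)^{-1}b\bigr)x
\]
is the unique section with $x\wedge x'=e$ and $\gamma x'=(1+\lambda)x'$. By uniqueness, these sections agree on overlapping rectangles.

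Next we take valuations. The ring $S_0$ is principal, so we can trivialize the norm of $\cL$ from $S$ to $S_0$. This normalizes the sums in
\[
\Psi(s,r):=\inf_{\val w=s}\sum_{\lambda(y)=w}\nu_r(x_y),\qquad
\Psi'(s,r):=\inf_{\val w=s}\sum_{\lambda(y)=w}\nu_r(x'_y).
\]
Here $s$ is rational, $\Psi$ is defined for all small $r$, and $\Psi'$ is defined on the good pairs of depth $N$. Let $(x_1,x_2)$ be the coordinates of $\varphi_1^kx$ in an integral basis over $S$. Consider the Gauss valuation of $N_{S/S_0}(x_1+Xx_2)$ at $(s,r/Q^k)$, with $\val X=0$. It is an infimum of affine functions of $(s,r)$, and it tends to $\Psi(s,r)$ as $k\to\infty$. So $\Psi$ is concave, and so is $\Psi'$. Gauss valuations are multiplicative, so $\Psi+\Psi'$ is the infimum over $w$ of $\sum_y(\nu_r(x_y)+\nu_r(x_y'))$. Lemma \ref{pair} gives
\begin{equation}\label{affine}
-mcs\le\Psi+\Psi'\le0.
\end{equation}

Put $g(s):=\Psi(s,\beta s)-\Psi(s,\alpha s)$. By the Frobenius equation for $x$ and our supposition, $\Psi(s,Qr)-\Psi(s,r)$ lies between two positive constants. Compare the slope of $\Psi(s,\cdot)$ on $[\alpha s,\beta s]$ with its slopes on $[\alpha s/Q,\alpha s]$ and $[\beta s,Q\beta s]$. By concavity we get
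\begin{equation}\label{between}
0<c_1\le g(s)\le c_2,
\end{equation}
with constants independent of $j$, $s_2$ and $N$.

On the other hand, put $A:=(s,\alpha s)$ and $B:=(s,\beta s)$. The point $(A+B)/3$ is equal to $\frac13A+\frac23\cdot\frac B2$ and also to $\frac13B+\frac23\cdot\frac A2$. The concavity of $\Psi$ and $\Psi'$, together with \eqref{affine}, gives
\[
\Psi(A)+2\Psi(\tfrac B2)\le3\Psi(\tfrac{A+B}3)\le-\Psi'(B)-2\Psi'(\tfrac A2)\le\Psi(B)+2\Psi(\tfrac A2)+2mcs.
\]
So $g(s/2)\le\frac12g(s)+mcs$. Iterating, $g(2^{-j}s_2)\le2^{-j}(c_2+2jmcs_2)$. For large $j$ this contradicts \eqref{between}.
\end{proof}

\subsection{Slopes near an interior point.}

\begin{prop}\label{interior}
Let $V$ be a free representation of $G_K$ of rank two over $E\langle z\rangle$, and let $a\in E\langle z\rangle$ be non-zero. Assume that $V_z$ has a period with eigenvalue $a(z)$ for all small $z\in E^\times$. Then $a(0)\neq0$.
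\end{prop}
\begin{proof}
Suppose that $a(0)=0$. Fix a small irrational $r$ and put $J:=[r/Q,Qr]$. After shrinking the disc we can choose a basis of $D(V)^J$. A non-zero element $g$ of the field $\cR^{[r,r]}$ has a unique dominant monomial, whose exponent we call $n(g)$. We have $n(gg')=n(g)+n(g')$. With $\partial:=u\frac{d}{du}$, looking at the dominant monomial gives
\begin{equation}\label{exp}
\val n(g)\ge v_r(\partial g/g).
\end{equation}

Let $\psi$ be a function on $J$ for which $\psi(Qr)-\psi(r)$ and $\psi(r)-\psi(r/Q)$ are both $h+O(1)$. Let $g\in\cR^J$ satisfy $v_{r'}(g)\ge\psi(r')$ on $J$ and $v_r(g)\le\psi(r)+\theta$. Evaluating the dominant monomial of $g$ at the two ends of $J$, we get
\begin{equation}\label{size}
h-\theta-O(1)\le(Q-1)v_r(u)\,n(g)\le Q(h+\theta)+O(1).
\end{equation}

Let $A$ be a large integer, and put $z_i:=p^{(4Q)^iA}$ for $i=1,2,3$. Let $x_i$ be the coordinate vector of a period at $z_i$, and put $\psi_i(r'):=v_{r'}(x_i)$. The matrix of $\varphi_1$ and its inverse are bounded on the disc. So $\psi_i$ satisfies the condition above with $h=h_i:=\mu(4Q)^iA$, for a constant $\mu>0$. The Lie algebra of $\Gamma_K$ kills the periods, and it acts on $\cR^{[r,r]}$ by a non-zero multiple of $\partial$. Hence $\partial x_i=\mathcal{N}(z_i)x_i$ for a matrix $\mathcal{N}$ which is analytic in $z$. In particular $v_r(\mathcal{N}(z_i)-\mathcal{N}(0))\ge A-O(1)$.

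For $i<j$ put $w_{ij}:=\det(x_i,x_j)$ and $\theta_{ij}:=v_r(w_{ij})-\psi_i(r)-\psi_j(r)\ge0$. Suppose that $\theta_{ij}\ge\sqrt A$. Then $\psi_i(r)$ and $\psi_j(r)$ are attained by coordinates $g_i$ and $g_j$ in the same position, and $v_r(x_i/g_i-x_j/g_j)=\theta_{ij}$. The differential equations give
\[
v_r(\partial g_j/g_j-\partial g_i/g_i)\ge\sqrt A-O(1).
\]
By \eqref{exp}, $\val(n(g_j)-n(g_i))\ge\sqrt A-O(1)$. But by \eqref{size} the integer $n(g_j)-n(g_i)$ is positive and is $O(A)$. This is impossible for large $A$.

So all $\theta_{ij}<\sqrt A$. The differential equations now give
\[
v_r\bigl(\partial w_{ij}/w_{ij}-\mathrm{tr}\,\mathcal{N}(0)\bigr)\ge A-\sqrt A-O(1).
\]
By \eqref{exp}, $\val(n(w_{13})-n(w_{12}))\ge A/2$. We apply \eqref{size} to $\psi_i+\psi_j$ and note that $h_1+h_3\ge2Q(h_1+h_2)$. We find that $n(w_{13})-n(w_{12})$ is positive and is $O(A)$. This is again impossible.
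\end{proof}

\section{Non-ordinary components near the boundary.}
In this section and the next, $P=\{v\}$, $K=F_v$, $d=d_v$ and $a=a_v$. We fix a non-ordinary component $Z$ of $\cE$. It lies over a connected component $\cW^0$ of $\cW$, which is an open polydisc.

The map $(\kappa,a^{-1})$ is finite from $Z$ onto an irreducible component of the Fredholm hypersurface. This component is the zero set of a Fredholm series $\Delta_Z=\sum_{n\ge0}c_nX^n$ with $c_0=1$ (\cite[\S1.3]{CM}, \cite[\S4]{Con}). Since $\val a\ge0$, we have $c_n\in\cO[[T_1,\dots,T_d]]$. Let $\mu_n\in[0,\infty]$ be the minimum of the valuations of the coefficients of $c_n$.

\begin{prop}\label{mu}
We have $\liminf_n\mu_n/n<\infty$.
\end{prop}
\begin{proof}
Suppose that $\mu_n/n\to\infty$. Let $m$ be the largest index with $\mu_m=0$.

First we show that $c_n=0$ for $n>m$. If not, choose $\kappa_0\in\cW^0$ of finite order with $c_n(\kappa_0)\neq0$. We restrict to the weights $\kappa_0\cdot(\omega\circ N_{K/\Q_p})$, where $\omega$ runs over the characters of $\Z_p^\times/\text{torsion}$. These form an open disc with a coordinate $T$. Let $\mu_i'\ge\mu_i$ be the minimum of the valuations of the coefficients of the restriction of $c_i$.

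Since $\mu_n'<\infty$ and $\mu_i'/i\to\infty$, the lower convex hull of the points $(i,\mu_i')$ has a vertex at some $j\ge n$, and $\mu_j'>0$. Choose a rational $h$ strictly between the two slopes at this vertex. We have $\val c_i\ge\mu_i'$ everywhere, and $\val c_j\to\mu_j'$ as $\val T\to0$. So on an annulus $0<\val T\le s$, exactly $j$ reciprocal zeros of $\Delta_Z$ have valuation $<h$, and none has valuation $h$. Their valuations have sum $\val c_j\ge\mu_j'$. Let $C$ be the normalization of the part $\val a\le h$ of the pullback of $Z$ to this annulus. It is finite and flat over the annulus. The sum of $\val a$ over a fibre lies between $\mu_j'/j$ and $h\deg C$.

Let $K'$ be a finite extension of $K$ on which $\kappa_0(\chi_{\mathrm{LT}})$ is trivial, and put $V:=\rho|_{G_{K'}}\otimes\omega(\chi)^{-1}$ on $C$. The character $N_{K/\Q_p}(\chi_{\mathrm{LT}})/\chi$ is unramified. So by Theorem \ref{known}(3), $V$ satisfies condition (2) of Proposition \ref{boundary}, with an eigenvalue whose valuation is a fixed positive multiple of $\val a$. Moreover $\det V=\chi^{-1}\omega(\chi)^{-2}$. Hence $\lambda=\chi(\gamma)^{-1}(1+T)^b-1$ with $b\in\Z_p\setminus\{0\}$, and condition (1) holds for small $s$. This contradicts Proposition \ref{boundary}.

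So $\Delta_Z$ is a polynomial of degree $m\ge1$. Up to sign, $c_m$ is the product of its reciprocal zeros. It is not a unit of $\cO[[T_1,\dots,T_d]]$, because $Z$ is non-ordinary. As $\mu_m=0$, it vanishes at a point of $\cW^0$. Take a one dimensional closed disc in $\cW^0$ on which $c_m$ vanishes only at the centre.

The pullback of $Z$ to the punctured disc is finite over it. Let $C^*$ be its normalization. The function $a$ and the elements of $\T$ are bounded on $C^*$, so their characteristic polynomials extend over the centre. Thus they are functions on the normalization $C$ of the disc in $C^*$, and $\rho$ extends to $C$. Since $c_m$ tends to zero at the centre, $a$ vanishes at some point of $C$. Now apply Proposition \ref{interior} to $\rho|_{G_K}\otimes\kappa(\chi_{\mathrm{LT}})^{-1}$ on a small disc around this point. We get a contradiction.
\end{proof}

\begin{corollary}\label{many}
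Let $h>\liminf_n\mu_n/n$ and let $\kappa_1\in\cW(E)$. Let $\eta$ run over the characters of finite order with $\kappa_1\eta\in\cW^0$. Then the number of reciprocal zeros of $\Delta_Z(\kappa_1\eta,X)$ of valuation $<h$, counted with multiplicity, is unbounded.
\end{corollary}
\begin{proof}
If this number is at most $N$, then $\val c_n(\kappa_1\eta)\ge(n-N)h$ for all $\eta$. We have $\inf_\eta\val c_n(\kappa_1\eta)=\mu_n$. Indeed, after a translation of $\cW^0$, which does not change $\mu_n$, the points $\kappa_1\eta$ are the points $T_i=\zeta_i-1$ with $\zeta_i$ of $p$-power order. Substituting roots of unity of large order, one variable after another, increases the minimal valuation of the coefficients by as little as we wish. So $\mu_n\ge(n-N)h$ for all $n$, contrary to the choice of $h$.
\end{proof}

\section{Forms which are analytic at one embedding.}
In this section we carry out step 3. Fix an embedding $\sigma$ of $K$ and an integer $n\ge0$, and put $\kappa_1:=\prod_{\tau\ne\sigma}\tau^n$. Let $\cW_{\sigma,n}\subset\cW^0$ be the curve defined by $\wt_\tau\kappa=n$ for all $\tau\ne\sigma$, and let $Z_{\sigma,n}$ be its preimage in $Z$. For $\kappa\in\cW_{\sigma,n}$, let $\cS^\sigma(\kappa)\subset\cS(\kappa)$ be the subspace killed by $\partial_\tau^{2n+1}$ for all $\tau\ne\sigma$. It is stable under $\T$ and $U_v$. We extend scalars to $\Cp$.

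Fix $\eta_1$ of finite order with $\kappa_1\eta_1\in\cW^0$. For $s$ in a small closed disc around $0$, the characters
\[
\kappa(s):=\kappa_1\eta_1\exp(s\,\sigma\circ\log)
\]
lie in $\cW_{\sigma,n}$. We use one radius of analyticity $p^{-m}$ for all of them.

\subsection{A finiteness theorem.}

\begin{lemma}\label{ode}
Put $\xi:=p\frac{d}{dy}$. Let $L=\sum_{i\ge0}a_i\xi^i$, where the $a_i\in\Cp\langle y\rangle$ tend to zero and are not all zero. Then the kernel of $L$ on $\Cp\langle y\rangle$ is finite dimensional.
\end{lemma}
\begin{proof}
We use the Gauss norm. Let $k$ be the largest index with $|a_k|$ maximal. Suppose that $\phi_0,\dots,\phi_k$ are independent solutions. Their Wronskian is non-zero. So there are elements $e_j$ of the fraction field such that $b_i:=\sum_je_j\xi^i\phi_j$ satisfies $b_0=\dots=b_{k-1}=0$ and $b_k=1$. The $b_i$ tend to zero. Let $i\ge k$ be the first index with $|b_i|$ maximal.

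Write $\xi^{i-k}L=\sum_la_l'\xi^l$. Then $\sum_la_l'b_l=0$. The Leibniz rule gives $|a_l'-a_{l-i+k}|\le|pa_k|$. Hence the term $l=i$ has norm $|a_kb_i|$, and every other term has smaller norm. This is a contradiction.
\end{proof}

\begin{prop}\label{finite}
Let $f\in\T$ be injective on $M$. For all but finitely many $s$, the kernel of $f$ on $\cS^\sigma(\kappa(s))$ is finite dimensional.
\end{prop}
\begin{proof}
Let $H\subset I_v$ be a uniform open subgroup which is small with respect to $m$ and $\eta_1$. Put $W:=\bigotimes_{\tau\ne\sigma}(\mathrm{Sym}^{2n}\otimes\det^{-n})\circ\tau$. As a representation of $H$, the target of the forms in $\cS^\sigma(\kappa(s))$ is $\bigoplus_b\mathcal{B}_{b,s}\otimes W$. Here $b$ runs modulo $p^m$, and $\mathcal{B}_{b,s}=\Cp\langle y\rangle$ with $y=\sigma((z-b)/p^m)$. The action is
\begin{equation}\label{action}
(\phi|g)(y)=j_g(y)^s\phi(y+e_g(y)),\qquad j_g:=\sigma\bigl((cz+d)^2/\det g\bigr),
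\end{equation}
with $j_g-1$ and $e_g$ in $p^3\cO\langle y\rangle$. So the kernel of $f$ embeds in $\bigoplus_b\Hom_{\Lambda(H)}(N,\mathcal{B}_{b,s})$, where $N:=(M/fM)\otimes W^\vee$ with the diagonal action.

The module $M\otimes W^\vee$ is finite free over $\Lambda(H)$, and $f\otimes1$ is injective on it. So $N$ has rank zero, and each of its finitely many generators is killed by a non-zero element of $\Lambda(H)$. It therefore suffices to show that a non-zero $\omega\in\Lambda(H)$ has finite dimensional kernel on $\mathcal{B}_{b,s}$ for almost all $s$.

Formula \eqref{action} defines an action for every $s\in\cO_{\Cp}$. By Taylor's formula, $g$ acts as $\sum_ij_g^s\frac{e_g^i}{p^ii!}\xi^i$, and the $i$-th coefficient is divisible by $p^i$. Integrating against the measure $\omega$, we see that $\omega$ acts as $\sum_ia_i(s,y)\xi^i$, with $a_i\in E\langle s,y\rangle$ tending to zero.

Suppose that all the $a_i$ are zero. For $s\in\Z_{\ge0}$, the polynomials of degree at most $2s$ form the representation $(\mathrm{Sym}^{2s}\otimes\det^{-s})\circ\sigma$, so $\omega$ kills its matrix coefficients. As $s$ varies, these coefficients span the algebra of regular functions on $\mathrm{PGL}_2$, composed with $\sigma$. This algebra separates the points of $H$, so it is dense in the continuous functions by Kaplansky's Stone--Weierstrass theorem. Hence $\omega=0$, which is false.

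So some $a_i$ is non-zero, and then $a_i(s,\cdot)\ne0$ for all but finitely many $s$. We conclude by Lemma \ref{ode}.
\end{proof}

\subsection{From the boundary to the centre.}

\begin{thm}\label{zerodiv}
Assume that $(2n+1)\val\pi>\liminf_i\mu_i/i$. If $f\in\T$ vanishes on $Z_{\sigma,n}$, then $f$ is not injective on $M$.
\end{thm}
\begin{proof}
Put $h:=(2n+1)\val\pi$. Choose $k$ with $\log\cO_K^\times\subset p^{-k}\cO_K$. By Schneider--Teitelbaum \cite[Theorem 3.6]{ST}, the locally $\sigma$-analytic characters $\psi$ of $p^{-k}\cO_K$ form an open unit disc $\mathbb{D}$ over $\Cp$. We map $\mathbb{D}$ to $\cW_{\sigma,n}$ by $\psi\mapsto\kappa_\psi:=\kappa_1\eta_1\cdot(\psi\circ\log)$. The image contains the $\kappa(s)$. It also contains all the weights $\kappa_1\eta$ of Corollary \ref{many}, because characters of finite order extend from $\log\cO_K^\times$ to $p^{-k}\cO_K$.

Let $\Xi\subset\mathbb{D}\times\mathbb{A}^1$ be the set of $(\psi,X)$ for which there is a non-zero $\Phi\in\cS^\sigma(\kappa_\psi)$ with $XU_v\Phi=\Phi$ and $f\Phi=0$. Buzzard's construction \cite{Bu}, applied to $U_v$ and $f$ on the spaces $\cS^\sigma$, gives a curve which is finite over $\mathbb{D}\times\mathbb{A}^1$. The set $\Xi$ is the image of the zero locus of $f$ on this curve. So $\Xi$ is a closed analytic subset.

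Factor the pullback of $\Delta_Z$ to $\mathbb{D}$ into irreducible Fredholm series (\cite[\S4]{Con}). Let $\Delta'$ be the product, with multiplicities, of those factors which have a reciprocal zero of valuation $<h$ over some point of $\mathbb{D}$. By Corollary \ref{many}, $\Delta'$ is not a polynomial.

A reciprocal zero of valuation $<h$ comes from a point of $Z_{\sigma,n}$. The corresponding eigenform is killed by $f$, and it lies in $\cS^\sigma$ by Lemma \ref{theta}. So $\Xi$ contains a non-empty open subset of the zero set of each factor of $\Delta'$. By irreducibility, $\Xi$ contains the whole zero set of $\Delta'$.

A non-zero function on $\mathbb{D}$ has countably many zeros. So, outside a countable set of $s$, the series $\Delta'(\kappa(s),X)$ is not a polynomial and has infinitely many zeros. For these $s$, the operator $U_v$ has infinitely many eigenvalues on the kernel of $f$ in $\cS^\sigma(\kappa(s))$. Here we use that eigenforms of finite slope do not depend on the radius of analyticity. By Proposition \ref{finite}, $f$ is not injective on $M$.
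\end{proof}

\section{Components of the Hecke algebra.}
In this last section we determine the zero divisors on $M$ and prove the main theorems.

\subsection{Associated primes of completed homology.}

\begin{lemma}\label{tangent}
Let $P$ be arbitrary and let $y$ be a classical non-CM point of $\Spec\T[1/p]$. The tangent vectors at $y$ are classes in $\mathrm{H}^1(G_F,\mathrm{ad}^0\rho_y)$ which lie in $\mathrm{H}^1_f$ at every place outside $P$. The tangent space injects into
\[
\bigoplus_{v\in P}\mathrm{H}^1(G_{F_v},\mathrm{ad}^0\rho_y)/\mathrm{H}^1_f(G_{F_v},\mathrm{ad}^0\rho_y),
\]
and the summand at $v$ has dimension $2d_v$.
\end{lemma}
\begin{proof}
Let $w\mid p$ and $w\notin P$. The classical points are semi-stable of fixed weights at $w$, and they are dense in the reduced scheme $\Spec\T[1/p]$. By \cite{Ki}, tangent vectors are semi-stable at $w$. The local components of $y$ are generic. So at every finite place we have $\mathrm{H}^2=0$ and $\mathrm{H}^1_g=\mathrm{H}^1_f$, where $\mathrm{H}^1_g$ means $\mathrm{H}^1$ away from $p$ (\cite[\S1]{Al16}). Newton--Thorne \cite{NT} proved that $\mathrm{H}^1_f(G_F,\mathrm{ad}\,\rho_y)=0$ for every non-CM cuspidal Hilbert eigenform of regular weight. This gives the injectivity. Finally, at $v$ we have $\dim\mathrm{H}^1=\dim\mathrm{H}^0+3d_v$ and $\dim\mathrm{H}^1_f=\dim\mathrm{H}^0+d_v$.
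\end{proof}

\begin{prop}\label{ass}
Let $P=\{v\}$. The associated primes of the $\T$-module $M$ are the minimal primes of $\T$. Every irreducible component of $\Spec\T[1/p]$ has dimension $2d_v$.
\end{prop}
\begin{proof}
The ring $\T$ embeds in a finite direct sum of copies of $M$, so its minimal primes are associated. Conversely, let $\fq$ be an associated prime. Put $Y:=\Spec(\T/\fq)[1/p]$ and $M':=M[\fq]$. The subspace $M'$ is stable under $G$, and its annihilator is $\fq$. We extend scalars to finite extensions of $E$ when necessary.

First we choose a point of $Y$. Fix a character $\eta$ of $\cO_K^\times$ of finite order with $\eta^2\ne1$. Let $\sigma_\eta$ be the representation of $G_0:=\mathrm{PGL}_2(\cO_K)$ which is the type of the principal series with inertial characters $\eta^{\pm1}$ (\cite{He}). Multiply the matrix coefficients of $\sigma_\eta$ by the $\Q_p$-regular functions on $G_0$. The closed span of these products is an ideal of $C(G_0,E)$ without a common zero, so it is the whole ring. Also $\Pi$ is a direct summand of a finite sum of copies of $C(G_0,E)$. Hence a dense subspace of $\Pi$ is spanned by irreducible locally algebraic subrepresentations $\Pi_1$ whose smooth parts are principal series of this type.

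Consider the $\Pi_1$ which are not orthogonal to $M'$. Their Hecke eigensystems are points of $Y$. An element of $\T$ which vanishes at all these points kills $M'$, by the density just proved, and so it lies in $\fq$. Thus these points are Zariski dense in $Y$. We choose such a $\Pi_1$ whose point $y$ is a regular point of $Y$.

The two characters of the Jacquet module give eigenforms $\Phi^\pm$ of finite slope whose values at $z=0$ are non-zero vectors of $\Pi_1$ (see \cite{Lo}). They define points $y^\pm\in\cE$ above $y$, of weights $\eta^{\pm1}\prod_\tau\tau^{n_\tau}$. The sum of the two slopes is $\sum_\tau(2n_\tau+1)\val\pi>0$. Since $\Pi_1$ is irreducible, none of its non-zero vectors is orthogonal to $M'$. So $\Phi^\pm(M')\ne0$.

Next we show that some irreducible component $Z^\pm$ of $\cE$ through $y^\pm$ maps into $Y$. If not, prime avoidance gives an $f\in\fq$ which is not identically zero on any component through $y^\pm$. Let $\mathcal{P}\subset\cS(\kappa_\Omega)$ be a summand as in Theorem \ref{known}(1), supported on a small neighbourhood of $y^\pm$, with $\Omega$ connected. The determinant $\vartheta\in\cO(\Omega)$ of $f$ on $\mathcal{P}$ is non-zero, and $\vartheta\mathcal{P}\subset f\mathcal{P}$. The elements of $f\mathcal{P}$ vanish on $M'$, and $\cA_{\kappa_\Omega}$ has no $\vartheta$-torsion. So all the elements of $\mathcal{P}$ vanish on $M'$. Then so does $\Phi^\pm$, which is a contradiction.

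Now we show that $Z^+\times_{Y^{\mathrm{rig}}}Z^-$ has dimension zero at $(y^+,y^-)$. At a nearby point we have one Galois representation $\rho'$ and two weights $\kappa^\pm$. Theorem \ref{known}(3) gives non-zero maps $\cR(\delta^\pm)\to D(\rho'|_{G_K})$ with $\delta^\pm|_{\cO_K^\times}=\kappa^\pm$. Both $\wt_\tau\kappa^+$ and $\wt_\tau\kappa^-$ are the Sen weight close to $n_\tau$, so they are equal. Hence $\kappa^+/\kappa^-$ has finite order. It is close to $\eta^2$, so it is equal to $\eta^2$.

Therefore $\delta^+/\delta^-$ is not algebraic, and the images of the two maps do not lie in one submodule of rank one. Their exterior product is a non-zero map $\cR(\delta^+\delta^-)\to D(\chi^{-1})$. So $2\wt_\tau\kappa^+\in\Z$ for all $\tau$. This leaves countably many weights, and thus countably many points. So the fibre product has dimension zero at $(y^+,y^-)$.

Since $Y$ is regular at $y$, the fibre product is locally cut out of $Z^+\times Z^-$ by $\dim Y$ equations. We conclude that $\dim Y\ge2d_v$.

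Finally, one of $Z^\pm$ is non-ordinary. By Theorem \ref{known}(2) and Remark \ref{CM}, $Y$ contains a classical non-CM point. At this point $\Spec\T[1/p]$ has dimension at most $2d_v$, by Lemma \ref{tangent}. So $Y$ is an irreducible component, of dimension $2d_v$.
\end{proof}

\subsection{Proofs of the main theorems.}

\begin{thm}\label{curve}
Let $P=\{v\}$ and let $Z$ be a non-ordinary component of $\cE$. For every $\sigma$ and all sufficiently large $n$, the images of $Z$ and of the curve $Z_{\sigma,n}$ have the same Zariski closure in $\Spec\T[1/p]$. This closure is an irreducible component, of dimension $2d_v$.
\end{thm}
\begin{proof}
By Proposition \ref{mu}, Theorem \ref{zerodiv} applies for large $n$. So the ideal of $Z_{\sigma,n}$ in $\T$ consists of zero divisors on $M$. By Proposition \ref{ass} and prime avoidance, it lies in a minimal prime $\fq$. It contains the ideal of $Z$, which is prime. Hence both ideals are equal to $\fq$.
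\end{proof}

\begin{thm}\label{main}
Let $P$ be arbitrary, and let $Z$ be a component of $\cE$ which is non-ordinary at every $v\in P$. The Zariski closure $Y$ of the image of $Z$ is an irreducible component of $\Spec\T[1/p]$, of dimension $2d_P$.
\end{thm}
\begin{proof}
Choose a very classical point of $Z$ whose image $y$ is a regular point of $Y$. It is not CM by Remark \ref{CM}. For $v\in P$, let $\T_v$ and $\cE_v$ be the Hecke algebra and the eigenvariety for the set $\{v\}$, with the weights of $y$ at the other places. Both $\T$ and $\T_v$ are quotients of $R$, and we take all closures in $\Spec R[1/p]$.

Consider the subspace of $Z$ on which the weights away from $v$ are those of $y$. It has dimension $d_v$ at our point. Near this point the slopes are constant. So by Lemma \ref{theta} the eigenforms are classical at the places of $P\setminus\{v\}$, and we get a map from a neighbourhood in this subspace to $\cE_v$. The map preserves the weight, so it has discrete fibres. Its image is therefore Zariski dense in at least one irreducible component $Z_v$ of $\cE_v$ through our point.

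The component $Z_v$ is non-ordinary, and its closure $Y_v$ satisfies $y\in Y_v\subset Y\cap\Spec\T_v[1/p]$. By Theorem \ref{curve}, $\dim Y_v=2d_v$. By Lemma \ref{tangent} for $\T_v$, the tangent space of $Y_v$ at $y$ maps onto the summand at $v$ and to zero in the other summands.

This holds for every $v\in P$, so the tangent space of $Y$ at $y$ has dimension at least $2d_P$. Since $y$ is a regular point, $\dim Y\ge2d_P$. By Lemma \ref{tangent} for $\T$, the scheme $\Spec\T[1/p]$ has dimension at most $2d_P$ at $y$. This proves the theorem.
\end{proof}

\appendix
\section{List of notations}
\begin{itemize}
\item[0:] $F$, $P$, $d_v$, $d_P$, $\wt_\tau$, $D(V)$, $\cR(\delta)$, $\mathrm{unr}(a)$.
\item[1:] $\T$, $\Pi$, $M$, $\rho$, $R$, $G$, $\Lambda(H)$, $\cW$, $\cA_\kappa$, $\cS(\kappa)$, $U_v$, $\cE$, $a_v$.
\item[2:] $u$, $v_r$, $\cR_S^J$, $\gamma$, $Q$, $\varphi_1$, $\nu_r$.
\item[3:] $\cW^0$, $\Delta_Z$, $c_n$, $\mu_n$.
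\item[4:] $\cW_{\sigma,n}$, $Z_{\sigma,n}$, $\cS^\sigma(\kappa)$, $\kappa(s)$.
\end{itemize}

\end{document}
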